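# There are at least $(\log x)^{1-o(1)}$ irregular primes up to $x$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best known lower bound for the number of irregular primes up to $x$ is $(1+o(1))\log\log x/\log\log\log x$, due to Luca, Pizarro-Madariaga and Pomerance. We prove unconditionally the lower bound $(1+o(1))\log x\,\log\log\log x/(\log\log x)^2$. This also exceeds the bound that those authors obtained under unproved Diophantine hypotheses. On average, and for arbitrarily large $x$, we reach the order $\log x/\log\log x$. The method applies equally to Euler numbers, generalized Bernoulli numbers and Hurwitz numbers.

## 1. Introduction

We write $\log_2x=\log\log x$ and $\log_3x=\log\log\log x$. The letters $p,q$ denote primes.

An odd prime $p$ is *irregular* if it divides the class number of $\mathbb Q(\zeta_p)$. By Kummer's criterion, this happens exactly when $p$ divides the numerator of one of the Bernoulli numbers $B_2,B_4,\dots,B_{p-3}$. It is *E-irregular* if it divides one of the Euler numbers $E_2,E_4,\dots,E_{p-3}$. Let $I(x)$ be the number of irregular primes up to $x$. Siegel [Si] conjectured that $I(x)\sim(1-e^{-1/2})\pi(x)$.

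### Previous results

Jensen [J] proved in 1915 that there are infinitely many irregular primes. Carlitz [Ca] proved the same for E-irregular primes, and Ernvall [E] did so for the irregular primes attached to any Dirichlet character. Metsänkylä [M] showed that infinitely many irregular primes lie outside any given proper subgroup of $(\mathbb Z/m\mathbb Z)^\times$.

To our knowledge, the best quantitative result is that of Luca, Pizarro-Madariaga and Pomerance [LPP] (see also the accounts in [HKMS, Se]):
$$
I(x)\ge(1+o(1))\frac{\log_2x}{\log_3x}. \tag{1}
$$
They proved the same bound for E-irregular primes. Under unproved hypotheses from Diophantine approximation, they improved both bounds to
$$
\gg \frac{\log x}{(\log_2x)^2}. \tag{2}
$$

Hu, Kim, Moree and Sha [HKMS] showed that a positive proportion of primes are irregular with respect to the Genocchi numbers $2(1-2^n)B_n$. Those primes come from the factor $1-2^n$, so their result does not bound $I(x)$.

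### New results

All results below are unconditional. The first improves (1) exponentially, and exceeds the conditional bound (2) by an unbounded factor.

**Theorem 1.** *As $x\to\infty$,*
$$
I(x)\ge(1+o(1))\frac{\log x\,\log_3x}{(\log_2x)^2}.
$$
*The same bound holds for the number of E-irregular primes up to $x$.*

**Theorem 2.** *For all large $x$,*
$$
\int_2^x\frac{I(t)}{t\log t}\,dt\gg\frac{\log x}{\log_2x}.
$$
*Moreover,*
$$
\limsup_{x\to\infty}\frac{I(x)}{\log x/\log_2x}\ge\frac38 .
$$

For comparison, the number of $k$ for which the numerator of $|B_{2k}|/2k$ is at most $x$ is $(\frac12+o(1))\log x/\log_2x$. For arbitrarily large $x$, Theorem 2 therefore gives three quarters of what one would get if each of these numerators supplied one new prime.

Now let $\chi$ be a primitive Dirichlet character of conductor $f$ and order $m$, and let $B_{n,\chi}\in\mathbb Q(\zeta_m)$ be its generalized Bernoulli numbers. Call a prime $p\nmid 2f$ *$\chi$-irregular* if $v_{\mathfrak p}(B_{n,\chi})>0$ for some prime ideal $\mathfrak p\mid p$ of $\mathbb Q(\zeta_m)$ and some $n$ with $2\le n\le p-2$ and $(-1)^n=\chi(-1)$.

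The trivial character gives the irregular primes. The character of conductor $4$ gives the E-irregular primes, since for it $E_{2k}=-2B_{2k+1,\chi}/(2k+1)$.

**Theorem 3.** *Let $\chi$ be primitive of order $m$, and let $\eta$ be any Dirichlet character modulo $m$. Let $I_{\chi,\eta}(x)$ count the $\chi$-irregular primes $p\le x$ with $\eta(p)=1$. Then, as $x\to\infty$,*
$$
I_{\chi,\eta}(x)\ge\Big(\frac1{\varphi(m)^2}+o(1)\Big)\frac{\log x\,\log_3x}{(\log_2x)^2},
\qquad
\int_2^x\frac{I_{\chi,\eta}(t)}{t\log t}\,dt\gg_\chi\frac{\log x}{\log_2x}.
$$

Theorem 3 contains Theorem 1 and the first assertion of Theorem 2.

For non-real $\chi$ it also produces irregular primes *inside* a proper subgroup of residue classes, whereas results of Jensen–Metsänkylä type produce them outside one. Indeed, suppose $\ell\mid m$, where $\ell$ is $4$ or an odd prime, and let $\eta$ be induced by a faithful character of $(\mathbb Z/\ell\mathbb Z)^\times$. Then both bounds hold for the $\chi$-irregular primes $p\equiv1\pmod\ell$.

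Finally, the Hurwitz numbers $H_k\in\mathbb Q$ are defined by
$$
\sum_{0\ne\lambda\in\mathbb Z[i]}\lambda^{-4k}=\frac{(2\varpi)^{4k}}{(4k)!}H_k,
\qquad \varpi=2\int_0^1\frac{dt}{\sqrt{1-t^4}} .
$$
They replace the Bernoulli numbers in the elliptic analogue of Kummer's criterion [CW].

**Theorem 4.** *Let $I_H(x)$ count the primes $p\le x$ that divide the numerator of some $H_k$ with $4\le 4k<p-1$. Then, as $x\to\infty$,*
$$
I_H(x)\ge\Big(\frac12+o(1)\Big)\frac{\log x\,\log_3x}{(\log_2x)^2},
\qquad
\int_2^x\frac{I_H(t)}{t\log t}\,dt\gg\frac{\log x}{\log_2x}.
$$

These bounds remain far from Siegel's conjecture, and they say nothing about the infinitude of regular primes.

### Outline of the method

As in [LPP], we start from Euler's formula for $\zeta(2k)$ and the fact that $\zeta(2k)$ is very close to $1$. We use no lower bounds for linear forms in logarithms. Instead we count products of many values at once.

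The numbers $\log\zeta(2k)$ decay geometrically, so the products of distinct subsets of $\{\zeta(2),\dots,\zeta(2N)\}$ are distinct. On the other hand, such a product is a power of $\pi$ times a rational number, and each prime occurs in it with one of only $N^{O(1)}$ exponents. Hence $\gg N/\log N$ primes must occur.

This is not yet enough, because the factorials in Euler's formula already supply that many primes. We therefore first apply an integer difference operator that removes from $\log\zeta(2k)$ the contributions of all prime powers below $y$. The resulting sequence decays roughly like $y^{-2k}$, and yields about $y^{2N}$ distinct products. The exponents grow by a factor $e^{O(y)}$, which is harmless when $y=o(\log N)$. This gains a factor $\log_2N$ and makes the small primes negligible.

## 2. Removing the small Euler factors

Call a sequence $(u_k)_{k\ge1}$ of complex numbers an *Euler series* if
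$$
u_k=\sum_{w\in W}c(w)w^{-k},
$$
where $c:W\to\mathbb C$ is bounded and the following two conditions hold.

* **(E1)** The set $W\subset\mathbb Z[i]$ is stable under complex conjugation. Every $w\in W$ has $|w|=n^2$ for some prime power $n\ge2$, and each $n$ arises from at most two elements $w$.
* **(E2)** There is $\delta>0$ with the following property. For every large $y$ there is a prime power $n\in[y,2y]$ such that $n^2\in W$, no other element of $W$ has absolute value $n^2$, and $|c(n^2)|\ge\delta/n$.

The basic example is $u_k=\log\zeta(2k)$, with $W=\{q^{2j}:q\text{ prime},\ j\ge1\}$ and $c(q^{2j})=1/j$. Gaussian integers are needed only for Theorem 4.

In Sections 2 and 3, constants may depend on the sequences and the number field, but not on $y$ or $N$.

**Lemma 5.** *Let $(u_k)$ be an Euler series. For every sufficiently large $y$ there is a polynomial $P(X)=\sum_jP_jX^j\in\mathbb Z[X]$ with*
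$$
\deg P\le4y,\qquad \sum_j|P_j|\le e^{O(y)},
$$
*such that the numbers $z_k=\sum_jP_ju_{k+j}$ satisfy*
$$
0<|z_{k+1}|\le 2y^{-2}|z_k|\quad\text{and}\quad |z_k|\le y^{-k}\qquad\text{for all }k\ge y^3. \tag{3}
$$

*Proof.* Choose $n\in[y,2y]$ as in (E2), and put
$$
P(X)=\prod_{w\in W,\ |w|<n^2}(1-wX).
$$
By (E1), $P$ has integer coefficients and degree at most $2n\le4y$. By Chebyshev's estimate,
$$
\sum_j|P_j|\le\prod_{\substack{\nu<n\\ \nu\text{ a prime power}}}(1+\nu^2)^2=e^{O(y)}.
$$

We have
$$
z_k=\sum_{w\in W}c(w)P(1/w)\,w^{-k},
$$
and the terms with $|w|<n^2$ vanish. Each factor of $P(n^{-2})$ has absolute value at least $1-(n-1)^2/n^2\ge1/n$. Hence
$$
|c(n^2)P(n^{-2})|\ge\delta n^{-2n-1}.
$$
Also $|P(1/w)|\le4^n$ whenever $|w|\ge n^2$. So for $k\ge y^3$, the terms with $|w|>n^2$ contribute
$$
\ll4^n\sum_{\nu\ge n+1}\nu^{-2k}\ll4^n(n+1)^{-2k}.
$$
The ratio of this contribution to the term $w=n^2$ is
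$$
\ll n(2n)^{2n}(1+1/n)^{-2k}\le n(2n)^{2n}e^{-k/n}\le\exp\big(O(y\log y)-y^2/2\big).
$$
Therefore, uniformly for $k\ge y^3$,
$$
z_k=c(n^2)P(n^{-2})\,n^{-2k}\big(1+O(e^{-y})\big).
$$
Since $y\le n\le 2y$ and $0<|c(n^2)P(n^{-2})|\ll4^n$, both parts of (3) follow for large $y$. ∎

**Lemma 6.** *In the setting of Lemma 5, let $J$ be a finite set of integers $k\ge y^3$, and let $D=\lfloor y^2/4\rfloor$. If $y$ is sufficiently large, then the numbers*
$$
\exp\Big(\sum_{k\in J}a_kz_k\Big),\qquad (a_k)\in\{0,1,\dots,D\}^J,
$$
*are pairwise distinct.*

*Proof.* Let $(d_k)$ be the difference of two distinct vectors, so that $|d_k|\le D$. Let $k_0$ be the least index with $d_{k_0}\neq0$. By (3),
$$
\Big|\sum_{k>k_0}d_kz_k\Big|\le D\,\frac{2y^{-2}}{1-2y^{-2}}\,|z_{k_0}|<|z_{k_0}|.
$$
Thus $\sum d_kz_k\ne0$. Also $|\sum d_kz_k|\le D\sum_{k\ge y^3}y^{-k}<1$. Hence $\sum d_kz_k\notin2\pi i\mathbb Z$. ∎

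## 3. The counting argument

Let $K\subset\mathbb C$ be a number field of degree $g$. Write $\|\mathfrak p\|$ for the norm of a prime ideal, and $h$ for the absolute logarithmic Weil height. We use the following standard facts [BG, Chapter 1].

* The height is Galois invariant, $h(\alpha\beta)\le h(\alpha)+h(\beta)$, and $h(1/\alpha)=h(\alpha)$.
* For $\alpha\in K^\times$ we have $\sum_{\mathfrak p}|v_{\mathfrak p}(\alpha)|\log\|\mathfrak p\|\le2g\,h(\alpha)$.
* For $T\ge1$, the ring of integers of $K$ has $O(T^g)$ units of height at most $T$. This follows from Dirichlet's unit theorem.

Theorems 1, 2 and 4 need only $K=\mathbb Q$. In that case $h(a/b)=\log\max(|a|,|b|)$ for coprime $a,b$, and these facts are immediate.

Call a sequence $(\alpha_k)_{k\ge1}$ in $K^\times$ *admissible* if
$$
h(\alpha_k)\ll k\log(2k)\qquad\text{and}\qquad\alpha_k=\rho_0\,\rho_1^{\,k}\exp(u_k)
$$
for some $\rho_0,\rho_1\in\mathbb C^\times$ and some Euler series $(u_k)$. Let $S_N$ be the set of prime ideals $\mathfrak p$ such that $v_{\mathfrak p}(\alpha_k)\ne0$ for some $k\le N$.

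**Proposition 7.** *For each admissible sequence there are constants $C,y_0>0$ such that, whenever $y_0\le y\le\log N$,*
$$
\sum_{\mathfrak p\in S_N}\log\Big(1+\frac{e^{Cy}N\log N}{\log\|\mathfrak p\|}\Big)\ge2N\log y-CN. \tag{4}
$$

*Proof.* Take $P$, $z_k$ and $D$ from Lemmas 5 and 6, and let $J=\mathbb Z\cap[y^3,N-4y]$. If $y_0$ is large, then $|J|\ge N-2y^3>0$.

For $a=(a_k)\in\{0,\dots,D\}^J$, define integers $b_1,\dots,b_N$ and an element $\beta(a)\in K^\times$ by
$$
\sum_{l=1}^Nb_lX^l=P(X)\sum_{k\in J}a_kX^k,\qquad\beta(a)=\prod_{l=1}^N\alpha_l^{b_l}.
$$
Then $|b_l|\le e^{O(y)}$. So, for a suitable constant $C_1$,
$$
h(\beta(a))\le T:=e^{C_1y}N^2\log N.
$$
Since $y\le\log N$, we have $T=N^{O(1)}$. Let $Z$ be the number of distinct fractional ideals $(\beta(a))$. We bound $Z$ from both sides.

*Lower bound.* We have $\sum_lb_lu_l=\sum_ka_kz_k$, and hence
$$
\beta(a)=\rho_0^{\sum b_l}\,\rho_1^{\sum lb_l}\,\exp\Big(\sum_{k\in J}a_kz_k\Big).
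$$
By Lemma 6, the triple $\big(\beta(a),\sum b_l,\sum lb_l\big)$ determines $a$. The last two entries take only $N^{O(1)}$ values.

If two values of $\beta$ generate the same ideal, their quotient is a unit of height at most $2T$. There are $N^{O(1)}$ such units. Therefore
$$
Z\ge(D+1)^{|J|}N^{-O(1)}\ge(y^2/4)^{N-2y^3}N^{-O(1)}.
$$
As $y^3\log y\ll N$, this gives
$$
\log Z\ge2N\log y-O(N). \tag{5}
$$

*Upper bound.* Each ideal $(\beta(a))$ has the form $\prod_{\mathfrak p\in S_N}\mathfrak p^{e_{\mathfrak p}}$, with $e_{\mathfrak p}\in\mathbb Z$ and $\sum|e_{\mathfrak p}|\log\|\mathfrak p\|\le2gT$. By Rankin's trick, for every $s>0$,
$$
Z\le e^{2gTs}\prod_{\mathfrak p\in S_N}\ \sum_{r\in\mathbb Z}\|\mathfrak p\|^{-s|r|}
\le e^{2gTs}\prod_{\mathfrak p\in S_N}\Big(1+\frac2{s\log\|\mathfrak p\|}\Big).
$$
Take $s=N/(2gT)$, so that $2/s=4g\,e^{C_1y}N\log N$. Comparison with (5) gives (4). ∎

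Let $R_N$ be the set of rational primes $p>5N$ that lie below some ideal of $S_N$.

**Proposition 8.** *For each admissible sequence,*
$$
|R_N|\ge\Big(\frac2g+o(1)\Big)\frac{N\log_2N}{\log N}. \tag{6}
$$
*Suppose also that $\mathcal P$ is a set of primes containing $R_N$ for all large $N$, and that for some $\kappa>0$ we have $\log p\le(\kappa+o(1))N\log N$ uniformly for $p\in R_N$. Then the counting function of $\mathcal P$ satisfies*
$$
\mathcal P(x)\ge\Big(\frac2{g\kappa}+o(1)\Big)\frac{\log x\,\log_3x}{(\log_2x)^2},
\qquad
\int_2^x\frac{\mathcal P(t)}{t\log t}\,dt\gg\frac{\log x}{\log_2x}. \tag{7}
$$

*Proof.* Let $N$ be large and $y_0\le y\le\log N/\log_2N$. Then every summand in (4) is at most $(1+o(1))\log N$.

At most $g$ prime ideals lie above any rational prime. So by the prime number theorem, the ideals above primes $p\le5N$ contribute at most $6gN$ to (4). Since $\|\mathfrak p\|\ge p$ for $\mathfrak p\mid p$, we obtain
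$$
g\sum_{p\in R_N}\log\Big(1+\frac{e^{Cy}N\log N}{\log p}\Big)\ge2N\log y-(C+6g)N. \tag{8}
$$

First take $y=\log N/\log_2N$. The right side of (8) is $(2+o(1))N\log_2N$, and the left side is at most $(g+o(1))|R_N|\log N$. This proves (6).

Next fix $\kappa'>\kappa$ and put $N=\lfloor\log x/(\kappa'\log_2x)\rfloor$. For large $x$ we have $R_N\subset\mathcal P\cap[1,x]$. Applying (6) and letting $\kappa'\to\kappa$ gives the first bound in (7).

For the second bound, fix $y\ge y_0$ with $2\log y\ge C+7g$. Since $\log p\ll N\log N$ on $R_N$, there is a constant $C_2$ such that
$$
\log p+e^{Cy}N\log N\le C_2N\log N\qquad(p\in R_N).
$$
Given a large $x$, take the largest $N$ with $C_2N\log N\le\log x$. Then $R_N\subset\mathcal P\cap[1,x]$, and (8) gives
$$
\int_2^x\frac{\mathcal P(t)}{t\log t}\,dt
=\sum_{\substack{p\in\mathcal P\\ p\le x}}\log\frac{\log x}{\log p}
\ge\sum_{p\in R_N}\log\frac{C_2N\log N}{\log p}\ge N\gg\frac{\log x}{\log_2x}. \qquad∎
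$$

## 4. Proof of Theorems 1 and 3

Let $K=\mathbb Q(\zeta_m)$, so that $g=\varphi(m)$. Write $\chi(-1)=(-1)^\epsilon$ with $\epsilon\in\{0,1\}$. For $k\ge1$ put
$$
n=2k+\epsilon,\qquad\gamma_k=\frac{B_{n,\chi}}{n!}.
$$
In this section $a$ runs over the integers $1\le a\le m$ coprime to $m$, and $\sigma_a$ is the automorphism $\zeta_m\mapsto\zeta_m^a$ of $K$. Each $\chi^a$ is primitive, with the same conductor and parity as $\chi$.

We need two classical formulas [W, Chapter 4]. First, the identity $L(1-n,\chi^a)=-B_{n,\chi^a}/n$ and the functional equation give
$$
\sigma_a(\gamma_k)=\frac{B_{n,\chi^a}}{n!}=\omega_a\Big(-\frac{f^2}{4\pi^2}\Big)^kL(2k+\epsilon,\bar\chi^{\,a}), \tag{9}
$$
where $\omega_a\ne0$ does not depend on $k$. Second,
$$
B_{n,\chi}=\sum_{r=1}^f\chi(r)\sum_{j=0}^n\binom njB_j\,r^{n-j}f^{j-1}.
$$

Put $\Delta_n=f\prod_{q\le n+1}q=e^{O(n)}$. By the second formula and the von Staudt–Clausen theorem, $\Delta_nB_{n,\chi}$ is an algebraic integer. By (9) it is nonzero, and
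$$
|\sigma_a(\Delta_nB_{n,\chi})|\le\exp\big(n\log n+O(n)\big)\qquad\text{for all }a. \tag{10}
$$
In particular, $h(\gamma_k)\ll k\log(2k)$.

Let $t(a)=\sum_{\eta'}\eta'(a)$, where $\eta'$ runs over the distinct Galois conjugates of $\eta$. Then $t(a)\in\mathbb Z$ and $t(1)>0$. Define
$$
\alpha_k=\prod_a\sigma_a(\gamma_k)^{t(a)}.
$$
In the two cases of Theorem 1 we have $m\le2$, and simply $\alpha_k=\gamma_k$.

**Step 1: the sequence $(\alpha_k)$ is admissible.** The height bound follows from the one for $\gamma_k$.

Put $\Theta(X)=\sum_at(a)X^a$. By (9) and the Euler product, $\alpha_k=\rho_0\rho_1^k\exp(u_k)$ for some $\rho_0,\rho_1\in\mathbb C^\times$, where
$$
u_k=\sum_q\sum_{j\ge1}\frac{\Theta(\bar\chi(q^j))}{j\,q^{j\epsilon}}\,(q^{2j})^{-k}.
$$
The coefficients are bounded, and (E1) is clear.

The polynomial $\Theta(X)/X$ is nonzero and has degree less than $m$. So $\Theta(\xi)\ne0$ for some $m$-th root of unity $\xi$. Since $\chi$ has order $m$, we have $\bar\chi=\xi$ on some reduced residue class modulo $f$. By the prime number theorem for arithmetic progressions, this class contains a prime $q\in[y,2y]$ for all large $y$. The coefficient of $(q^2)^{-k}$ then has absolute value at least $|\Theta(\xi)|/q$. This proves (E2).

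**Step 2: the primes in $R_N$ are $\chi$-irregular and not too large.** Let $N\ge fm$ and $p\in R_N$. Choose $\mathfrak p\mid p$ and $k\le N$ with $v_{\mathfrak p}(\alpha_k)\ne0$.

Since $p>5N$, we have $n\le2N+1\le p-2$ and $p\nmid m\,\Delta_n\,n!$. Thus the integers
$$
v(a):=v_{\mathfrak p}(\sigma_a\gamma_k)=v_{\sigma_a^{-1}\mathfrak p}(B_{n,\chi})
$$
are all nonnegative, and at least one is positive. Hence $p$ is $\chi$-irregular.

Moreover, $p$ divides the norm of the nonzero algebraic integer $\Delta_nB_{n,\chi}$. So (10) gives
$$
\log p\le(2\varphi(m)+o(1))N\log N.
$$

**Step 3: these primes satisfy $\eta(p)=1$.** The Frobenius automorphism $\sigma_p$ fixes $\mathfrak p$. Hence $v(pa)=v(a)$, with arguments read modulo $m$. For each conjugate $\eta'$ of $\eta$, it follows that
$$
\sum_a\eta'(a)v(a)=\eta'(p)\sum_a\eta'(a)v(a).
$$
If $\eta(p)\ne1$, then $\eta'(p)\ne1$ for every $\eta'$, and all these sums vanish. Adding them gives $v_{\mathfrak p}(\alpha_k)=\sum_at(a)v(a)=0$, a contradiction.

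Proposition 8 now applies with $g=\varphi(m)$ and $\kappa=2\varphi(m)$. This proves Theorem 3, and with it Theorem 1 and the first assertion of Theorem 2. ∎

For the trivial character, (6) also gives information about irregular pairs.

**Corollary 9.** *At least $(2+o(1))N\log_2N/\log N$ primes $p>5N$ divide the numerator of one of $B_2,B_4,\dots,B_{2N}$. Consequently there are infinitely many primes $p$ that divide the numerator of some $B_{2k}$ with*
$$
2\le 2k\le(1+o(1))\frac p{\log_2p}.
$$

*Proof.* The first statement is (6). By the prime number theorem, the largest of these primes satisfies $p\ge(2+o(1))N\log_2N$. Since $t/\log_2t$ is eventually increasing, $p/\log_2p\ge(2+o(1))N$. ∎

In the opposite direction, it is shown in [Ch] that for fixed $A>1/2$, almost all primes $p$ divide no numerator of $B_{2k}$ with $2k\le\sqrt p/(\log p)^A$.

## 5. Proof of Theorem 4

Hurwitz [H] proved that $H_k$ is rational with squarefree denominator, and that every prime $q$ dividing this denominator satisfies $q-1\mid4k$. The denominator is therefore $e^{O(k)}$. By the defining formula, the numerator is at most $\exp(4k\log k+O(k))$.

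Put $\alpha_k=H_k/(4k)!$, so that $h(\alpha_k)\ll k\log(2k)$. Unique factorization in $\mathbb Z[i]$ gives
$$
\alpha_k=4(2\varpi)^{-4k}\exp(u_k),\qquad u_k=\sum_\xi\sum_{j\ge1}\frac1j(\xi^{4j})^{-k},
$$
where $\xi$ runs over the Gaussian primes up to units.

The set $W=\{\xi^{4j}\}$ is stable under conjugation. The number $|\xi^{4j}|$ is the square of the norm of $\xi^j$. This norm is a prime power, and it arises from at most two pairs $(\xi,j)$. So (E1) holds.

For (E2), take a prime $q\equiv3\pmod4$ in $[\sqrt y,\sqrt{2y}]$ and put $n=q^2$. Then $n^2=q^4$ is the only element of $W$ with that absolute value, and its coefficient is $1$. Hence $(\alpha_k)$ is admissible, with $K=\mathbb Q$.

Every $p\in R_N$ divides the numerator of some $H_k$ with $4k\le4N<p-1$. In particular, $\log p\le(4+o(1))N\log N$. Now apply Proposition 8 with $g=1$ and $\kappa=4$. ∎

## 6. The constant $3/8$

It remains to prove the second assertion of Theorem 2. Here we use no difference operator. Instead we show directly that the factorials and denominators contribute negligibly to the count.

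Write $|B_{2k}|/2k=U_k/V_k$ in lowest terms. By the von Staudt–Clausen theorem and Kummer's congruences [IR, Chapter 15], every prime factor of $U_k$ is irregular, and
$$
V_k=\prod_{p-1\mid2k}p^{1+v_p(2k)}=e^{O(k)}.
$$
Euler's formula reads
$$
\zeta(2k)=\frac{(2\pi)^{2k}\,U_k}{2\,(2k-1)!\,V_k}. \tag{11}
$$
In particular, $\log U_k=2k\log k+O(k)$.

For $a\in\{0,1,2,3\}^N$ put
$$
U(a)=\prod_{k\le N}U_k^{a_k},\qquad V(a)=\prod_{k\le N}V_k^{a_k},\qquad F(a)=\prod_{k\le N}\big((2k-1)!\big)^{a_k}.
$$

**Lemma 10.** *Every fibre of the map $a\mapsto U(a)$ has at most $\exp\big(O(N\log_2N/\log N)\big)$ elements.*

*Proof.* For every integer $\nu\ge2$,
$$
3\sum_{j>k}\nu^{-2j}=\frac{3}{\nu^2-1}\,\nu^{-2k}\le\nu^{-2k},
$$
with strict inequality if $\nu>2$. The Dirichlet series of $\log\zeta$ has nonnegative coefficients, so
$$
3\sum_{j>k}\log\zeta(2j)<\log\zeta(2k).
$$
Hence the product $\prod_k\zeta(2k)^{a_k}$ determines $a$.

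By (11), $a$ is therefore determined by $U(a)$, $V(a)$, $F(a)$, $\sum a_k$ and $\sum ka_k$. The last two quantities take $N^{O(1)}$ values. It remains to count the pairs $(V(a),F(a))$. All their prime factors are at most $2N+1$. Let $N$ be large and put $L=\log N$.

There are $O(N/L^2)$ primes $p\le N/L$. At each of them the two valuations take $N^{O(1)}$ values. These primes account for $\exp(O(N/L))$ possibilities.

Let $p_1<\dots<p_r$ be the primes in $(N/L,\,2N+1]$, so that $r\sim2N/L$. For such a prime $p$ we have $p(p-1)>2N$. Thus $v_p(V_k)\le1$ for $k\le N$, and
$$
v_p(V(a))\le\frac{6N}{p-1}\ll L.
$$
The valuations of $V(a)$ at $p_1,\dots,p_r$ therefore account for $\exp(O(r\log L))$ possibilities.

For the factorials, put
$$
A(t)=\sum_{k\le N,\ 2k-1\ge t}a_k.
$$
For integers $t\le t'$ we have $0\le A(t)-A(t')\le3(t'-t)$. Since $p_i^2>2N$ and $2N/p_i<2L$,
$$
v_{p_i}(F(a))=\sum_{1\le j\le2L}A(jp_i).
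$$
It follows that
$$
0\le v_{p_i}(F(a))-v_{p_{i+1}}(F(a))\le12L^2(p_{i+1}-p_i).
$$
By the inequality of arithmetic and geometric means, the number of possibilities for the valuations of $F(a)$ at $p_1,\dots,p_r$ is at most
$$
N^{O(1)}\prod_{i<r}13L^2(p_{i+1}-p_i)\le N^{O(1)}\Big(\frac{26L^2N}{r-1}\Big)^{r-1}=\exp(O(r\log L)).
$$
Since $r\log L\ll N\log_2N/\log N$, the lemma follows. ∎

*End of the proof of Theorem 2.* Suppose that $\lambda>0$ and that $I(e^u)\le\lambda u/\log u$ for all large $u$. We must show that $\lambda\ge3/8$.

Put $\Phi(t)=\log(1+e^{-t}+e^{-2t}+e^{-3t})$. Each $U(a)$ is a product of irregular primes. So Lemma 10 gives, uniformly for $s>0$,
$$
\sum_{k\le N}\Phi(s\log U_k)=\log\sum_aU(a)^{-s}\le o(N)+\sum_{p\text{ irregular}}\log\frac1{1-p^{-s}}. \tag{12}
$$

The last sum equals
$$
\int_0^\infty I(e^u)\frac{s}{e^{su}-1}\,du.
$$
Let $s\to0$, and split the integral at $u_1=s^{-1}(\log(1/s))^{-2}$. Our assumption implies $I(e^u)\ll u$ for all $u>0$. As $s/(e^{su}-1)\le1/u$, the range $u\le u_1$ contributes $O(u_1)$.

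For $u>u_1$ we have $\log u\ge(1+o(1))\log(1/s)$. Since $\int_0^\infty t(e^t-1)^{-1}dt=\zeta(2)$, we obtain
$$
\sum_{p\text{ irregular}}\log\frac1{1-p^{-s}}\le(\lambda+o(1))\frac{\zeta(2)}{s\log(1/s)}. \tag{13}
$$

Fix $\tau>0$, take $s=\tau/(2N\log N)$, and let $N\to\infty$. The right side of (13) is $2\lambda\zeta(2)N/\tau+o(N)$. Uniformly for $k\le N$,
$$
s\log U_k=\frac{\tau k}N+O_\tau\Big(\frac1{\log N}\Big).
$$
So the left side of (12) is $\frac N\tau\int_0^\tau\Phi(t)\,dt+o(N)$. Therefore
$$
\int_0^\tau\Phi(t)\,dt\le2\lambda\zeta(2)\qquad\text{for every }\tau>0.
$$
Finally,
$$
\int_0^\infty\Phi(t)\,dt=\int_0^\infty\log\frac{1-e^{-4t}}{1-e^{-t}}\,dt=\frac34\zeta(2).
$$
Hence $\lambda\ge3/8$. ∎
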